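\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{nonsec}[equation]{}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Sn}{\overline{\mathbb R}^n}
\newcommand{\Bn}{\mathbb B^n}
\newcommand{\cB}{\overline B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{A Schwarz--Pick lemma for arbitrary domains in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

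\begin{abstract}
For a domain $G$ in $\Sn=\Rn\cup\{\infty\}$ and an integer $q\ge1$, we define an explicit M\"obius invariant distance $h_{G,q}$, which is a complete metric when $G$ omits more than $q$ points. We prove that for $q\ge q_0(n,K)$ every $K$-quasimeromorphic map between two domains satisfies a Schwarz--Pick inequality in these metrics, with constants independent of the domains. The best H\"older exponent has order $K^{-2/n}$, which answers a question of Rickman. Next, we show that for $n\ge3$ the metrics $h_{G,q}$ are, as a family, the largest ones with this property. To this end we prove that any $q$ points are omitted by a nonconstant quasimeromorphic map of $\Rn$ whose dilatation depends only on $n$ and $q$.
\end{abstract}
\maketitle

\section{Introduction}

The hyperbolic metric of a plane domain is conformally invariant and complete, and by the Schwarz--Pick lemma no holomorphic map increases it. In dimensions $n\ge3$ the role of holomorphic maps is played by quasiregular and quasimeromorphic maps \cite{Ri93,Vu88}. It is an old problem to find a metric on a general domain which serves these maps equally well.

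Each of the known candidates lacks something. F.~W.~Gehring and B.~G.~Osgood \cite{GO} proved a Schwarz--Pick inequality for the quasihyperbolic metric, but only for homeomorphisms. All quasimeromorphic maps are Lipschitz in the modulus metric, but T.~Sugawa, M.~Vuorinen and T.~Zhang \cite{SVZ} showed that this metric is complete only if the boundary is thick at each of its points. The same authors extended the Gehring--Osgood inequality to quasimeromorphic maps and the metric $\sigma_G$ of J.~Ferrand \cite{Fe}, provided that the target has uniformly perfect boundary, and they showed that this hypothesis cannot be dropped. Recently A.~Hinkkanen and P.~Khayo \cite{HK} used the planar estimate of A.~F.~Beardon and Ch.~Pommerenke \cite{BP} to define a metric in space. They proved the inequality for quasiconformal maps and observed that it fails for quasiregular ones. For targets with a finite boundary there is the following result of S.~Rickman, where $h_{\Bn}$ is the hyperbolic metric of the unit ball.

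\begin{ThmA}[\cite{Ri84}]
Let $Y\subset\Sn$ be the complement of a finite set whose cardinality is large enough in terms of $n$ and $K$. Let $\tau$ be a conformal metric on $Y$ with density $1/(|y-a|\log(1/|y-a|))$ near each puncture $a$. Then every $K$-quasimeromorphic map $f:\Bn\to Y$ satisfies $\tau(f(x),f(y))\le C(1+h_{\Bn}(x,y))$, where $C$ depends on $n$, $K$, $Y$ and $\tau$.
\end{ThmA}

Our goal is to treat all domains at once. Throughout, $G\subset\Sn$ is a domain whose complement $E$ has at least two points. For $q\ge1$ put
\[
w_{ab}(x)=\frac{|a-b|}{|x-a|\,|x-b|},\qquad
w_{G,q}(x)=\max_{a_0,\dots,a_q\in E}\ \min_{i<j}\,w_{a_ia_j}(x),
\]
with $w_{a\infty}(x)=1/|x-a|$. Then $w_G=w_{G,1}$ is the density of $\sigma_G$. We define
\begin{equation}\label{eq:def}
\beta_{G,q}=1+\log\frac{w_G}{w_{G,q}},\qquad
h_{G,q}(x,y)=\inf_\gamma\int_\gamma\frac{w_G}{\beta_{G,q}}\,ds,
\end{equation}
where $\gamma$ runs over the curves joining $x$ and $y$ in $G$. These quantities are M\"obius invariant. If $\card E>q$, then $h_{G,q}$ is a complete metric (Lemma \ref{lem:beta}); otherwise it vanishes. We have $\sigma_G=h_{G,1}\ge h_{G,2}\ge\cdots$, and on a ball all of these are constant multiples of the hyperbolic metric. The metric $h_{G,2}$ is a M\"obius invariant form of the Beardon--Pommerenke metric; compare \cite{GL,SV}.

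Our first result requires no hypothesis on either domain.

\begin{thm}\label{thm:SP}
For $n\ge2$ and $K\ge1$ there is $q_0=q_0(n,K)$ with the following property. If $q\ge q_0$ and $f:G\to G'$ is $K$-quasimeromorphic, then
\begin{equation}\label{eq:SP}
h_{G',q}(f(x),f(y))\le C\max\{h_{G,q}(x,y),\,h_{G,q}(x,y)^\alpha\}
\end{equation}
for all $x,y\in G$. Here $C=C(n,K,q)$ and $\alpha=c_nK^{-2/n}$, where $c_n>0$ depends only on $n$.
\end{thm}

This contains Theorem A. When $E$ has two points, the right side vanishes and we recover Rickman's Picard theorem \cite{Ri80}.

Rickman suggested that Theorem A holds in the form \eqref{eq:SP} with the classical exponent $\alpha=K_I^{1/(1-n)}$, where $K_I\le K$ is the inner dilatation. The question is recorded as open in \cite[\S3.3]{HK}. Since $2/n>1/(n-1)$ for $n\ge3$, our second result shows that the answer is negative for large $K$, and that the exponent in Theorem \ref{thm:SP} has the right order.

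\begin{thm}\label{thm:exp}
Let $n\ge3$, and let $G'$ omit more than $q$ points and have an isolated boundary point. If \eqref{eq:SP} holds with some $C$ and $\alpha\in(0,1]$ for all $K$-quasimeromorphic maps $\Bn\to G'$, then $\alpha\le C_nK^{-2/n}$.
\end{thm}

The hyperbolic metric is also the largest metric for which the Schwarz lemma holds. To state the counterpart of this fact, call a set $f(\cB(0,1/2))$ a \emph{$K$-disc} in $G$ if $f:\Bn\to G$ is $K$-quasimeromorphic. The \emph{Kobayashi distance} $\kappa_{G,K}(x,y)$ is the least number of $K$-discs in a chain from $x$ to $y$. Theorem \ref{thm:SP} gives $h_{G,q}\le C\kappa_{G,K}$ for $q\ge q_0(n,K)$. Our third result is the converse.

\begin{thm}\label{thm:kob}
For $n\ge3$ and $q\ge1$ there are $K$ and $C$, depending only on $n$ and $q$, such that $\kappa_{G,K}\le C(1+h_{G,q})$ in every domain $G$.
\end{thm}

Thus each of the two families dominates the other, uniformly over all domains. We do not claim that a given $K$ corresponds to a single $q$. Say that a pseudometric $d$ on $G$ has the \emph{Schwarz property} if, for each $K$, the $K$-discs have uniformly bounded $d$-diameter.

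\begin{cor}\label{cor:all}
Let $n\ge3$. A pseudometric $d$ on $G$ has the Schwarz property if and only if for every $q$ there is $C_q$ with $d\le C_q(1+h_{G,q})$. If $\card E>q$, then $h_{G,q}$ has the Schwarz property if and only if $\beta_{G,r}/\beta_{G,q}$ is bounded for every $r$.
\end{cor}

Rickman \cite{Ri85} for $n=3$, and D.~Drasin and P.~Pankka \cite{DP} for all $n\ge3$, proved that any finite set is omitted by a nonconstant quasiregular map of $\Rn$. The dilatation in these theorems is allowed to depend on the set. Theorem \ref{thm:kob} requires control over all degenerating configurations, and its proof gives the following uniform version.

\begin{thm}\label{thm:picard}
For $n\ge3$ and $q\ge2$ there is $K=K(n,q)$ such that any $q$ points of $\Sn$ are omitted by a nonconstant $K$-quasimeromorphic map $\Rn\to\Sn$.
\end{thm}

Section 2 contains the elementary properties of the metrics and the potential theory that we need. Theorem \ref{thm:SP} is proved in Section 3 and Theorem \ref{thm:exp} in Section 4. In Section 5 we construct branched covers of large degree and bounded dilatation. The remaining results are deduced from this construction in Section 6, which ends with an example and an open problem.

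\section{Preliminary notation and results}

We write $B(x,r)$, $\cB(x,r)$ and $S(x,r)$ for open balls, closed balls and spheres. A map is $K$-quasimeromorphic if its inner and outer dilatations are at most $K$; see \cite{Ri93} for the basic theory. The space $(G,\sigma_G)$ is proper and geodesic, and for $G\subset\Rn$ we have $1\le w_G(x)\dist(x,\pa G)\le2$; see \cite[Section 2]{SVZ}. For a finite set $A$, we denote by $w_A$ and $\sigma_A$ the Ferrand density and metric of $\Sn\setminus A$. We often use the identity
\begin{equation}\label{eq:grad}
\left|\nabla\log\frac{|x-a|}{|x-b|}\right|=w_{ab}(x).
\end{equation}

\begin{lem}\label{lem:beta}
Let $\card E>q$. Then $\beta_{G,q}$ is $2$-Lipschitz in $\sigma_G$. With $t=\sigma_G(x,y)/\beta_{G,q}(x)$ we have $h_{G,q}(x,y)\ge\frac12\log(1+2t)$, and $h_{G,q}(x,y)\le2t$ if $t\le1/4$. In particular, $h_{G,q}$ is a proper, hence complete, metric.
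\end{lem}

\begin{proof}
For $a\ne b$ and $c\ne d$ in $E$, \eqref{eq:grad} gives $|\nabla\log(w_{ab}/w_{cd})|\le w_{ac}+w_{bd}\le2w_G$. Maxima and minima preserve this bound. Thus, at $\sigma_G$-length $s$ along a curve from $x$, the function $\beta_{G,q}$ differs from $\beta_{G,q}(x)$ by at most $2s$. Integration gives both inequalities.
\end{proof}

\begin{nonsec}{\bf Normalization.}
Given $x\in G$, a M\"obius transformation achieves $x=\infty$ and $\diam E=1$. We then say that $G$ is \emph{normalized at $x$}. In this position
\[
\beta_{G,q}(x)=1+\log\frac1s,\qquad s=\max_{a_0,\dots,a_q\in E}\ \min_{i<j}|a_i-a_j|.
\]
\end{nonsec}

\begin{lem}\label{lem:norm}
Let $G$ be normalized, let $\beta=\beta_{G,q}(\infty)$, $s=e^{1-\beta}$ and $d=\dist(z,E)$.
\begin{enumerate}
\item We have $1\le d(1+2d)\,w_G(z)\le4$ and $\sigma_G(\infty,z)\ge\log(1+1/(2d))$.
\item The set $E$ is covered by $q$ closed balls of radius $s$ centred in $E$.
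\item If $\beta<\infty$, there is a set $A\subset E$ of $q+1$ points, with diameter $1$ and mutual distances at least $s/2$, such that $\sigma_G(\infty,z)\le16\,\sigma_A(\infty,z)$ whenever $\sigma_A(\infty,z)<\beta/5$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a\in E$ be nearest to $z$ and choose $b\in E$ with $|a-b|\ge1/2$. Then $w_{ab}(z)\ge1/(d(1+2d))$. Also $w_G(z)\le\min\{2/d,1/d^2\}$. These bounds and an integration give (1).

Choose $a_0,a_1\in E$ at distance $1$, and let $a_j\in E$ be farthest from $\{a_0,\dots,a_{j-1}\}$. Let $r$ be this distance for $j=q$, and put $A=\{a_0,\dots,a_q\}$. The points of $A$ are $r$-separated, so $r\le s$. The balls $\cB(a_j,r)$, $j<q$, cover $E$, so $s\le2r$. This gives (2) and the separation in (3). Finally, $\beta/5\le\log(1+1/(4s))$. By (1) applied to $A$, we have $\dist(z,A)>2s$ in the $\sigma_A$-ball of radius $\beta/5$ about $\infty$. There $d\ge\dist(z,A)/2$, and hence $w_G\le16w_A$.
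\end{proof}

\begin{nonsec}{\bf Extremals.}
Let $f$ be a nonconstant $K$-quasimeromorphic map omitting $a$ and $b$. Then $u=\log(|f-a|/|f-b|)$ is a free extremal of an integral $\int\langle\theta(x)\nabla u,\nabla u\rangle^{n/2}$ whose integrand lies between $|\nabla u|^n/K$ and $K|\nabla u|^n$ \cite[Ch.~VI]{Ri93}, \cite[Ch.~14]{HKM}. We call such functions, plus constants, \emph{extremals}. They satisfy the maximum principle, Harnack's inequality when positive, and interior and boundary H\"older estimates, with constants depending only on $n$ and $K$ \cite[Ch.~6]{HKM}. For Lipschitz $\eta\ge0$ with compact support, testing the Euler equation with $\eta^nu$ and with $\eta^nu^{1-n}$ gives
\begin{equation}\label{eq:cacc}
\int\eta^n|\nabla u|^n\le n^nK^2\!\int|u|^n|\nabla\eta|^n,\qquad
\int\eta^n|\nabla\log u|^n\le 2^nK^2\!\int|\nabla\eta|^n,
\end{equation}
the latter for $u>0$. Moreover, \eqref{eq:grad} gives
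\begin{equation}\label{eq:chain}
w_{ab}(f)\,|f'|\le K|\nabla u|\quad\text{a.e.}
\end{equation}
\end{nonsec}

\begin{lem}\label{lem:decay}
There is $c_n\in(0,1/2]$ such that, with $\alpha=c_nK^{-2/n}$, the energy $I(r)=\int_{B(z,r)}|\nabla u|^n$ of an extremal in $B(z,R)$ satisfies $I(r)\le e\,(r/R)^{n\alpha}I(R)$ for $r<R$.
\end{lem}

\begin{proof}
Use \eqref{eq:cacc} for $u-u(z)$ with a logarithmic cut-off, and then the maximum principle and the Sobolev inequality on spheres. For $t>0$ this gives
\[
I(r)\le C_n'K^2t^{1-n}\Big(\osc_{B(z,e^tr)}u\Big)^n\le C_nK^2t^{-n}I(e^{2t}r),
\]
where we may take $C_n\ge1$. Choose $t^n=eC_nK^2$ and iterate. The claim follows with $\alpha=1/(2nt)$.
\end{proof}

\section{The Schwarz--Pick inequality}

Let $\lambda\ge1$, and let $A=\{a_0,\dots,a_q\}\subset\Rn$ satisfy $2e^{-\lambda}\le|a_i-a_j|\le1$ for $i\ne j$. For a nonconstant $K$-quasimeromorphic map $f:G\to\Sn\setminus A$ put
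\[
v_i=\log^+\frac1{|f-a_i|},\qquad V=\lambda+\max_iv_i,\qquad u_{ij}=\log\frac{|f-a_j|}{|f-a_i|}.
\]
The open sets $\{v_i>\lambda\}$ are disjoint, and
\begin{equation}\label{eq:uv}
|u_{ij}-(v_i-v_j)|\le\log2<\lambda .
\end{equation}
The next lemma is a quantitative form of J.~L.~Lewis's proof \cite{Le} of the Picard theorem. What matters is that the constant does not depend on $\lambda$.

\begin{lem}\label{lem:harnack}
There are $q_0$ and $C$, depending only on $n$ and $K$, such that if $q\ge q_0$, then $V(y)\le CV(x)$ whenever $\sigma_G(x,y)\le1$.
\end{lem}

\begin{proof}
By M\"obius invariance and chaining, it suffices to assume $\cB(0,1)\subset G$ and to prove $V\le CV(0)$ in $B(0,1/100)$. Let $\theta=4V(0)$, $Z=\{z\in\Bn:V(z)\le\theta\}$ and $r(z)=(1-|z|)/100$. Let $M$ be the supremum of $V$ over the union of the balls $B(z,r(z))$, $z\in Z$. Choose $z\in Z$ such that $\sup_{B(z,r)}V\ge M/2$, where $r=r(z)$.

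We claim that $V\le C_1M$ in $B(z,4r)$. Let $y\in B(z,4r)\setminus Z$, let $z'\in Z$ be nearest to $y$, and put $\delta=|y-z'|<4r$. In $B(y,\delta)$ one fixed $v_i$ exceeds $3\lambda$. So for $j\ne i$ the extremal $u_{ij}$ is positive and comparable to $V$ in this ball. The point of $[y,z']$ at distance $\delta/10$ from $z'$ lies in $B(z',r(z'))$, because $r(z')\ge0.92\,r$. Harnack's inequality proves the claim.

Let $M_j=\lambda+\max_{\cB(z,2r)}v_j$. By \eqref{eq:uv}, $u_{ij}+M_j>v_i\ge0$ in $B(z,2r)$. Harnack's inequality gives $v_i\le C(\theta+M_j)$ in $B(z,r)$. Hence $M\le C_2(\theta+M_j)$ for every $j$.

Suppose that $M>4C_2\theta$. Then for every $j$ there is $y_j\in\cB(z,2r)$ with $v_j(y_j)\ge M/(2C_2)$. For $i\ne j$ we have $|u_{ji}|\le C_1M$ in $B(z,4r)$. So $u_{ji}$ oscillates by at most $M/(4C_2)$ in $B(y_j,\ep r)$ for some $\ep=\ep(n,K)<1$. By \eqref{eq:uv}, $v_j\ge M/(4C_2)-3\lambda>\lambda$ in this ball. These $q+1$ balls are therefore disjoint, and $q+1\le(3/\ep)^n$. If $q\ge q_0\ge(3/\ep)^n$, we conclude that $M\le4C_2\theta$.
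\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thm:SP}.}
We may assume that $f$ is nonconstant and that $G'$ omits more than $q$ points. Constants depend on $n$, $K$ and $q$. Normalize $G$ at $x$ and $G'$ at $f(x)$. Put $\beta=\beta_{G,q}(x)$ and $\beta'=\beta_{G',q}(f(x))$. If $\card E\le q$, let $\beta\ge1$ be an arbitrary finite number instead. We shall find $c_*>0$ such that
\begin{equation}\label{eq:local}
h_{G',q}(f(x),f(y))\le C\left(\frac{\sigma_G(x,y)}\beta\right)^\alpha\quad\text{if }\ \sigma_G(x,y)\le c_*\beta .
\end{equation}
By Lemma \ref{lem:beta}, this gives \eqref{eq:SP} for small $h_{G,q}(x,y)$, and the general case follows by subdividing a curve. If $\card E\le q$, we let $\beta\to\infty$.

Let $A$ be given by Lemma \ref{lem:norm}(3) for $G'$, and use the notation above with $\lambda=\beta'+1$.

\emph{Step 1. One omitted value is not approached.}
Cover $E$ by $q$ balls $\cB(b_k,\rho)$ with $b_k\in E$ and $\rho=e^{1-\beta}$. As long as two centres are within $8\rho$ of each other, discard one and replace $\rho$ by $9\rho$. We end with at most $q$ balls which cover $E$, have radius $\rho\le9^qe^{1-\beta}$, and have centres more than $8\rho$ apart. Let $D=\Sn\setminus\bigcup_k\cB(b_k,2\rho)$.

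Each boundary sphere of $D$ has $\sigma_G$-diameter at most $4\pi$. By Lemma \ref{lem:harnack}, $\max V\le C_0\min V$ on it. If $v_i>2C_0\lambda$ at some point of such a sphere, then the sphere is covered by the disjoint open sets $\{v_l>\lambda\}$, and so it lies in $\{v_i>\lambda\}$. There are $q+1$ indices and at most $q$ spheres. Hence for some $j$ we have $v_j\le2C_0\lambda$ on $\pa D$, and then in $D$, because $f$ is open. By \eqref{eq:uv}, the extremals
\[
U_i=u_{ij}+(2C_0+2)\lambda,\qquad i=0,\dots,q,
\]
are positive in $D$. They satisfy $U_i(x)=(2C_0+2)\lambda$ and $U_i-U_l=u_{il}$.

\emph{Step 2. An energy estimate.}
Let $\ell(z)=\log(1+1/(2\min_k|z-b_k|))$. Then $\ell(z)\le\sigma_G(x,z)$ by Lemma \ref{lem:norm}(1). Outside $D$ we have $\ell\ge\log(1+1/(4\rho))\ge4c\beta$ for some $c=c(q)>0$. Let $\eta$ be the function of $\ell$ which equals $1$ for $\ell\le2c\beta$, equals $0$ for $\ell\ge3c\beta$, and is linear in between. Polar coordinates about the points $b_k$ give $\int|\nabla\eta|^n\le C\beta^{1-n}$. By \eqref{eq:cacc}, the function $g=\sum_i|\nabla\log U_i|$ satisfies
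\begin{equation}\label{eq:energy}
\int_{\{\sigma_G(x,\cdot)<2c\beta\}}g^n\le C\beta^{1-n}.
\end{equation}

\emph{Step 3. From energy to distance.}
Let $c'\in\{c,c/2\}$, and let $\Phi$ be a continuous Sobolev function with $|\nabla\Phi|\le g$ in $\{\sigma_G(x,\cdot)<2c'\beta\}$. We claim that
\begin{equation}\label{eq:morrey}
|\Phi(y)-\Phi(x)|\le C(t/\beta)^\alpha\quad\text{if }\ t=\sigma_G(x,y)\le c'\beta .
\end{equation}
The claim is M\"obius invariant, so for its proof let $G\subset\Rn$. Fix a small $\delta=\delta(q)>0$. Divide a $\sigma_G$-geodesic from $x$ to $y$ by points $x_k$ into $m=\lceil t/\delta\rceil$ equal parts. The balls $B_k=B(x_k,10\delta\dist(x_k,\pa G))$ have bounded overlap, and their doubles lie in $\{\sigma_G(x,\cdot)<2c'\beta\}$. Each $U_i$ is comparable to a constant in $B_k$, so the decay in Lemma \ref{lem:decay} holds there for $g$, with a larger constant. Morrey's growth theorem \cite[Theorem 7.19]{GT} gives
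\[
|\Phi(x_{k+1})-\Phi(x_k)|\le C(t/m)^\alpha\|g\|_{L^n(B_k)}.
\]
By H\"older's inequality and \eqref{eq:energy}, the sum is at most $C(t/m)^\alpha(m/\beta)^{1-1/n}$. Since $m\le C\beta$ and $\alpha\le1-1/n$, this proves \eqref{eq:morrey}.

First take $\Phi=\log U_i$ and $c'=c$. We obtain $U_i\le C\lambda$ in $\{\sigma_G(x,\cdot)\le c\beta\}$. In this set \eqref{eq:chain} gives
\[
w_A(f)|f'|\le K\max_{i,l}|\nabla(U_i-U_l)|\le C'\lambda g .
\]
Now take $\Phi=\sigma_A(\infty,f)/(C'\lambda)$ and $c'=c/2$. As $\lambda\le2\beta'$, we obtain $\sigma_A(\infty,f(y))\le C\beta'(t/\beta)^\alpha$. For small $t/\beta$, Lemmas \ref{lem:norm}(3) and \ref{lem:beta} turn this into \eqref{eq:local}. \qed
\end{nonsec}

\section{The H\"older exponent}

\begin{lem}\label{lem:slow}
For $n\ge3$ and every integer $k\ge2$ there is a nonconstant $C_nk^n$-quasiregular map $F:\Rn\to\Rn\setminus\{0\}$ with $\log|F(x)|=O(|x|^\gamma)$ as $x\to\infty$, where $\gamma=k^{-2}$.
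\end{lem}

\begin{proof}
Write $x=(x_1,x',x_n)$, let $\|x'\|$ be the maximum norm, and put $\rho=\max\{1,|(x_1,x_n)|\}$. Let $Dx=(x_1,x'/k,x_n)$, and define
\[
g(x)=\rho^{\gamma-1}Dx,\qquad W=\{x:x_1>\phi(x)\},\qquad\phi(x)=\max\{\|x'\|,\tfrac12\rho^{1-\gamma}\}.
\]
Then $g$ maps $W$ homeomorphically onto $\Omega\times\R$, where $\Omega=\{(y_1,y'):y_1>1/2,\ \|y'\|<y_1/k\}$. Where $\rho>1$, the matrix $\rho^{1-\gamma}g'$ and its inverse are
\[
D-(1-\gamma)\frac{Dx\otimes\nabla\rho}\rho\qquad\text{and}\qquad D^{-1}+(\gamma^{-1}-1)\frac{x\otimes\nabla\rho}\rho .
\]
In $W$ their norms are at most $C_n$ and $C_nk^2$, and the first has determinant $\gamma k^{2-n}=k^{-n}$. Where $\rho=1$ we have $g'=D$. Thus $g$ is $C_nk^n$-quasiconformal in $W$. Replacing $x_1$ by $x_1-\phi(x)$ gives a $C_n$-bi-Lipschitz map of $W$ onto a half-space.

Next, $4k\Omega=\{y_1>2k,\ \|y'\|<y_1/k\}$ is $C_n$-bi-Lipschitz equivalent to the staircase $\Omega^*$ obtained on replacing $y_1/k$ by $\lfloor y_1/k\rfloor$. Indeed, first rescale $y'$ so that the profile becomes $\lfloor y_1/k\rfloor$, except for a ramp of slope $1$ before each jump. Then turn each ramp into a step by one fixed local map of the $(y_1,\|y'\|)$-plane.

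Let $Z(y,t)=e^t\theta_0(y)$ be a Zorich map \cite[I.3]{Ri93}, where $\theta_0$ maps the unit lattice cubes of $\R^{n-1}$ alternately onto the upper and lower hemispheres of $S^{n-1}$. Since $\pa\Omega^*$ consists of faces of lattice cubes, $Z$ maps $\pa\Omega^*\times\R$ into the equatorial hyperplane. The composition
\[
\text{half-space}\longrightarrow W\xrightarrow{\ 4kg\ }4k\Omega\times\R\longrightarrow\Omega^*\times\R\xrightarrow{\ Z\ }\Rn\setminus\{0\}
\]
therefore extends to $\Rn$ by reflection. The growth bound follows from $|g_n|\le\rho^\gamma$.
\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thm:exp}.}
We may assume that $0,\infty\notin G'$ and $\Bn\setminus\{0\}\subset G'$. We may also assume that $K$ is large. Let $k$ be the largest integer with $C_nk^n\le K$, and let $F$ be as in Lemma \ref{lem:slow}. For a suitable constant $a$ and all $R\ge1$, the map $f_R(x)=e^{-aR^\gamma}F(Rx)$ sends $\Bn$ into $B(0,1/2)\setminus\{0\}$.

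Fix $x,y$ with $|F(x)|\ne|F(y)|$. By \eqref{eq:grad}, the $\sigma_{G'}$-distance between $f_R(x/R)$ and $f_R(y/R)$ is at least $\big|\log(|F(x)|/|F(y)|)\big|>0$. By Lemma \ref{lem:beta}, $\beta_{G',q}=O(R^\gamma)$ at these points, so their $h_{G',q}$-distance is at least $cR^{-\gamma}$. On the other hand, $h_{\Bn}(x/R,y/R)=O(1/R)$. Letting $R\to\infty$ in \eqref{eq:SP} gives $\alpha\le\gamma=k^{-2}$. \qed
\end{nonsec}

\section{Branched covers of large degree}

Let $n\ge3$ and $p\ge2$. Fix distinct points $c_1=0,c_2,\dots,c_p$ in $B(0,1/4)$, with least mutual distance $\delta_0$. Fix $\ep_0\le\delta_0/4$ with $p\ep_0<1$, and put $X=\cB(0,1)\setminus\bigcup_iB(c_i,\ep_0)$.

\begin{prop}\label{prop:cover}
There are $K$ and $\nu>1$, depending only on $n$ and $p$, with the following property. For every integer $m\ge1$ and $\mu=\exp(1-\nu^m)$ there is a Lipschitz map
\[
F:X\to\cB(0,1/\mu)\setminus\bigcup_iB(c_i,\ep_0\mu)
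\]
which is $K$-quasiregular in the interior and has finite multiplicity, and there is $\varphi:S^{n-1}\to S^{n-1}$, such that for $|\xi|=1$ and all $i$
\[
F(\xi)=\varphi(\xi)/\mu,\qquad F(c_i+\ep_0\xi)=c_i+\ep_0\mu\,\varphi(\xi).
\]
\end{prop}

Maps of bounded dilatation and arbitrarily large degree onto spheres with holes go back to \cite{Ri85,HR} for $n=3$. P.~Pankka and J.-M.~Wu \cite{PW} constructed them for all $n\ge3$. We need two further features: the depths $\log(1/\mu)$ grow only geometrically with $m$, and all boundary maps agree. We therefore give an independent proof. From these papers and \cite{DP} we borrow the ideas of a Lakes of Wada partition and of inserting sheets along slits. The power map $P$ below is of the type used in \cite{Ma}.

The plan is to define $F$ on a handlebody which passes near every point, to extend it with folds, and then to cancel the folds against extra sheets.

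\begin{nonsec}{\bf Conventions.}\label{conv}
In the rest of this section, spaces, maps, balls and arcs are piecewise linear. We use regular neighbourhoods, coning, general position, the disc and annulus theorems, and the fact that the closure of the complement of a ball in a sphere is a ball \cite[Chs.~3, 5]{RS}. A map is \emph{positive} or \emph{negative} on a set if its Jacobian has that sign almost everywhere there.

``Bounded'' means bounded in terms of $n$ and $p$. We shall tile a sphere by cubes and make boundedly many rounds of constructions. Each round consists of local choices, and each choice depends only on what has been built within a bounded number of tiles. We divide the choices into boundedly many classes whose members are far apart, and treat the classes in turn. We make the same choice whenever the surroundings agree up to a similarity and a shift of the exponent of $P$. By induction, only finitely many local configurations occur in each round, for all $m$ together.
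\end{nonsec}

\begin{nonsec}{\bf Two moves.}\label{moves}
Let $O=\{|x_1|+\dots+|x_n|\le1\}$. Let $\pi_j:\Rn\to\Rn$ be the identity outside a small neighbourhood of $O$, project $O$ along the $x_j$-axis onto $O\cap\{x_j=0\}$, and map the rest homeomorphically onto the complement of this disc. Let $\tau$ be the reflection in $\{x_1=0\}$. If a map $F$ is $\tau$-invariant on $\pa O$, then $F\circ\pi_1^{-1}$ extends continuously across the disc. We use this in two ways.

\emph{Cancelling.} Suppose that two $n$-balls meet in a common boundary disc, and that a homeomorphism between them fixes this disc and preserves $F$. In a suitable chart their union is $O$ and the homeomorphism is $\tau$. Replacing $F$ by $F\circ\pi_1^{-1}$ removes both balls.

\emph{Zipping.} Suppose that in some chart $F$ is $\tau$-invariant on $\Delta=O\cap\{x_n=0\}$. Replace $F$ by $F\circ\pi_n\circ\pi_1^{-1}$. This cuts the manifold along $\Delta$ and glues each bank to itself by $\tau$. In particular, the points $x$ and $\tau x$ of $\pa\Delta$ become one point.

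Neither move changes the manifold or creates negative simplices.
\end{nonsec}

Let $M$ be the double of the cube $I=[0,1]^n$, with second copy $Q_\infty$. For an integer $b$, a \emph{cube of generation $s$} is a closed cube of the grid of side $b^{-s}$ in $I$. Its \emph{children} are its subcubes of generation $s+1$. We give $Q_\infty$ generation $0$.

\begin{lem}\label{lem:tiling}
There are $b$ and an odd $\nu\ge3$ such that the following holds for every $m\ge1$, with $d=\nu^{n-1}$. There are families $\cA_0=\{I\},\cA_1,\dots,\cA_m$ of \emph{active} cubes, where $\cA_{s+1}$ consists of exactly $d$ children of each cube of $\cA_s$. There is a tiling of $M$ by the cubes of $\cA_m$ and by cubes of generation at most $m$ with \emph{colours} $0,\dots,p$, such that:
\begin{enumerate}
\item[(a)] Coloured tiles which meet have the same colour and differ in generation by at most one. An active tile meets only tiles of generation $m$.
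\item[(b)] Each $Q\in\cA_s$, $s<m$, has a child $Q^i$ of each colour $i$. Put $Q^i=Q$ for $Q\in\cA_m$. If $Q_1$ is an active child of $Q$, then a bounded chain of tiles joins $Q_1^i$ to $Q^i$. Every tile is joined by a bounded chain to some $Q^i$.
\end{enumerate}
\end{lem}

\begin{proof}
Give $Q_\infty$ colour $0$. Suppose that (a) holds at stage $s$, and let $Q\in\cA_s$, scaled to unit size. The tiles of colour $i$ meet $Q$ in a union of faces, and these unions are disjoint for different $i$. On each facet shared by two active cubes mark $p+1$ interior points, one for each colour. Join the faces and marked points of colour $i$ by a nonempty tree running through the interior of $Q$, and call the resulting connected set $K_i(Q)$. Since $n\ge3$, these sets can be chosen disjoint, and their complement in $Q$ is connected. Only finitely many patterns are needed.

Let $O_i$ be the open $\eta$-neighbourhood of $K_i(Q)$ in $Q$, in the maximum norm. Here $\eta$ is so small that neighbourhoods of different colours have disjoint closures, also in adjacent cubes. Join $\pa Q\setminus\bigcup O_i$ and the frontiers of the $O_i$ by arcs, to form a connected polyhedron $Z\subset Q\setminus\bigcup K_i(Q)$ of dimension $n-1$. Enlarge $Z$ to a compact connected set $Z'\subset Q\setminus\bigcup K_i(Q)$ of volume at least $1/2$.

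For large $b$, no child of $Q$ meets both $Z'$ and some $K_i(Q)$. At most $Cb^{n-1}$ children meet $Z$, at least $b^n/2$ meet $Z'$, and both families are connected through facets. Choose $b$ and an odd $\nu$ with $Cb^{n-1}\le\nu^{n-1}\le b^n/2$. Adding children one at a time, we find an intermediate family of exactly $d$ children which is connected through facets. Declare these active. Any other child lies in some $O_i$ or misses them all. Give it colour $i$ in the first case and colour $0$ in the second. A coloured child which meets $\pa Q$ is of the first kind, and all children meeting $K_i(Q)$ have colour $i$. Hence (a) holds at stage $s+1$.

Let $Q^i$ be a child meeting $K_i(Q)$. The sets $K_i(Q_1)$ of the active children $Q_1$ of $Q$ are linked through the marked points, so the tiles $Q_1^i$ are joined to each other by bounded chains. By (a), any child of $Q$ of colour $i$ is joined, through children of that colour, to one which meets an active child $Q_1$. That one meets $K_i(Q_1)$. At the last stage the active children are themselves tiles, and the chains run through them. Finally, $Q_\infty$ meets $K_0(I)$. This proves (b).
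\end{proof}

\begin{nonsec}{\bf Proof of Proposition \ref{prop:cover}.}

\emph{Step 1. The target.}
Let $S$ be the double of $[-1,1]^{n-1}$, and call the common boundary of its two halves the equator. Extend the inclusion of the first half by reflections to $\theta:\R^{n-1}\to S$. The formula $L(\theta(x))=\theta(\nu x)$ defines a positive map $L:S\to S$ of degree $d$. It fixes $\xi_0=\theta(0)$, it maps the equator into itself, and its branch values lie in the equator. The map
\[
P(\xi,t)=(L\xi,\nu t)
\]
of $S\times[1,\infty)$ is piecewise a similarity, so its powers do not change dilatations.

By bi-Lipschitz maps, identify $S^{n-1}$ with $S$, and $X$ with a polyhedral sphere with $p+1$ holes. The boundary spheres of $X$ are parametrized by $\xi\mapsto\xi$ and $\xi\mapsto c_i+\ep_0\xi$. Attach to them \emph{legs} $S\times[1,\infty)$, numbered $0,\dots,p$, and call the result $N$. The formulas $e^{t-1}\xi$ and $c_i+\ep_0e^{1-t}\xi$ give a quasiconformal map of $N$ onto $\Rn\setminus\{c_1,\dots,c_p\}$. It takes the part $N_m$ of height $t\le\nu^m$ onto the required target.

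The \emph{axis} $T\subset N_m$ consists of the arcs $\{\xi_0\}\times[1,\nu^m]$ in the legs and a tree in $X$ joining them. The heights $\nu^k$ cut $T$ into \emph{segments}; the tree in $X$ counts as the central segment. For a connected union $T'$ of segments, put $k(T')=0$ if $T'$ contains the central segment. Otherwise let $\nu^{k(T')}$ be the least height in $T'$. By $P^0$ we mean the identity of $N$.

\emph{Step 2. A model manifold and a handlebody.}
Let $\Pi$ be a sphere with $d+1$ holes, with one \emph{upper} and $d$ \emph{lower} boundary spheres. We build a manifold $W$ from \emph{blocks}. Take a copy of $X$ for each $Q\in\cA_m$; it \emph{lies over} the central segment. Take a copy $(Q,i)$ of $\Pi$ for each $Q\in\cA_s$, $s<m$, and each colour $i$; it lies over the segment $[\nu^{m-s-1},\nu^{m-s}]$ of leg $i$. The lower spheres of $(Q,i)$ are glued to the upper spheres of the blocks $(Q_1,i)$, where $Q_1$ runs over the active children of $Q$. If $Q_1\in\cA_m$, we use the $i$th sphere of its copy of $X$ instead. The gluing maps are fixed in Step 3. The boundary of $W$ consists of the upper spheres of the $p+1$ blocks $(I,i)$.

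Let $\Gamma$ be the adjacency graph of the blocks. By Lemma \ref{lem:tiling}(b) and general position, embed $\Gamma$ in $M$ so that each vertex lies in the corresponding tile $Q^i$ and each edge meets boundedly many tiles. Let $\widehat H$ be a regular neighbourhood of $\Gamma$. \emph{Dividing discs} across the edges cut it into balls, one for each block. Let $V$ be the closure of $M\setminus\widehat H$, triangulated so that tiles and balls meet it in subcomplexes.

Let a tile of colour $i$ and generation $s\ge1$ lie over the segment $[\nu^{m-s},\nu^{m-s+1}]$ of leg $i$. Let active tiles lie over the central segment, and $Q_\infty$ over the top segment of leg $0$. By (a), tiles which meet lie over equal or adjacent segments. For a simplex $\sigma$ of $V$, take the segments of all tiles and balls meeting $\sigma$, together with their neighbours, and let $T_\sigma$ be the subtree they span. It has boundedly many segments, and it increases with $\sigma$.

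By (b), every $n$-simplex $\sigma$ of $V$ is the start of a bounded chain $\Omega_\sigma$ of $n$-simplices of $V$, consecutive ones sharing a facet, whose last member has a facet in $\pa V$ containing a point $z_\sigma$ of a dividing disc. Let $T^\sigma$ be the union of the subtrees of the simplices of $\Omega_\sigma$. Let $j_0$ bound the number of segments in any $T^\sigma$. This number is fixed before any of the maps below is chosen.

\emph{Step 3. Two maps of the model.}
The cone over $L$ is a map of an $n$-ball onto itself. Remove from its target a small open ball of regular values, and from its source the $d$ preimages. We obtain a positive map
\[
\psi:\Pi\to S\times[1,\nu].
\]
After parametrizing the boundary spheres of $\Pi$ by $S$, it is $\xi\mapsto(L\xi,\nu)$ on the upper sphere and $\xi\mapsto(\xi,1)$ on the lower ones. We use these parametrizations to glue $W$. The image $y_*$ of the cone point has only one preimage.

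Fix $\xi_1$ in the equator. Choose a tree $\Theta\subset\Pi$ which avoids the cone point and meets each boundary sphere exactly at $\xi_1$. Choose such a tree in $X$ too, disjoint from $T$. The union of $\psi(\Theta)$ and the branch values of $\psi$ has dimension at most $n-2$. After an isotopy of the target which is fixed on the boundary, this union misses the finitely many arcs $L^{-j_0}(\xi_0)\times[1,\nu]$.

Let $\psi_0$ be $\psi$ followed by a homeomorphism which is the identity near the boundary and near $\psi(\Theta)$, and which moves $y_*$ onto $\{\xi_0\}\times[1,\nu]$. By path lifting, the preimage of this arc under $\psi_0$ is connected. So it contains a tree joining the points $\xi_0$ of all boundary spheres.

Define $\Psi:W\to N_m$ to be the identity on the copies of $X$, and $P^{m-s-1}\circ\psi$, into leg $i$, on the block $(Q,i)$ with $Q\in\cA_s$. Define $\Psi_0$ in the same way from $\psi_0$. Both maps are continuous, and we orient $W$ so that they are positive. Let $U$ be a thin regular neighbourhood of the graph formed by the trees through the points $\xi_1$. We take it to meet all the copies of $S$ in the same disc. Then $\Psi_0=\Psi$ on $U$ and near the copies of $S$.

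Let $Y$ be a thin open regular neighbourhood of the axis which in the legs has the form $\{(\theta(x),t):\|x\|<\ep t\}$, with the maximum norm. We use it only up to height $\nu^{j_0}$. For a subtree $T'$ with at most $j_0$ segments, let $Y(T')$ be the open part of $Y$ which lies over $T'$ after heights are divided by $\nu^{k(T')}$. It is contractible. If $T'\subset T''$, then $P^{k(T')-k(T'')}$ maps $Y(T')$ into $Y(T'')$.

Let $W(T')$ be the union of the blocks over $T'$. Its components have boundedly many blocks. On $W(T')$ the definition of $\Psi$ has the form $\Psi=P^{k(T')}\circ\Psi_{T'}$. By the choice of $\psi$, if $U$ and $Y$ are thin enough, then
\begin{equation}\label{eq:covering}
\Psi_{T'}\ \text{is a covering map over}\ Y(T'),\quad\text{and}\quad\Psi_{T'}^{-1}(Y(T'))\cap U=\emptyset .
\end{equation}

\emph{Step 4. A map with folds.}
The trees through the points $\xi_0$, together with the central segments of the copies of $X$, form a graph in $\Psi_0^{-1}(T)$. Delete its arcs leading to $\pa W$. Let $H$ be $W$ minus a thin open regular neighbourhood of the remaining graph; then $U\subset H$. Cap off $\pa W$ by balls. Each block then meets $H$ in a ball, because the holes of the block and the neighbourhood of its tree together form a ball. Adjacent balls meet in discs. By the disc theorem we can identify the capped $H$ with $\widehat H$, ball by ball and preserving orientation. Then $M_0=H\cup V$ is $M$ with $p+1$ open balls removed. Put $F=\Psi_0$ on $H$.

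We extend $F$ over $V$ by induction on the dimension of the simplices, in the form
\[
F|\sigma=P^{k(T_\sigma)}\circ F_\sigma,\qquad F_\sigma:\sigma\to Y(T_\sigma),
\]
where $F_\sigma=P^{k(T_{\sigma'})-k(T_\sigma)}\circ F_{\sigma'}$ on each face $\sigma'$. On $\pa V$ the map $\Psi_0$ has this form, if the removed neighbourhood is thin. Each extension exists because $Y(T_\sigma)$ is contractible, and it can be made nondegenerate by general position.

Subdivide each $n$-simplex $\sigma$ into simplices which $F_\sigma$ embeds. Suppose that $F_\sigma$ is negative on one of them, say $\omega$. Choose a ball $B$ in the interior of $\omega$, and a ball $B'\subset Y(T_\sigma)$ with $F_\sigma(\omega)$ in its interior. Keeping the values on $\pa\omega$, redefine $F_\sigma$ so that it maps the shell $\omega\setminus B$ homeomorphically onto the shell between $\pa F_\sigma(\omega)$ and $\pa B'$, and maps $B$ homeomorphically onto $B'$. The new map is positive on the shell. So $F$ is now positive except on disjoint \emph{negative balls} $B$, of which boundedly many lie in each tile.

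On $\Omega_\sigma$ the map $F$ is $P^{k(T^\sigma)}$ composed with a map into $Y(T^\sigma)$. By \eqref{eq:covering} we can compose the latter with a branch of $\Psi_{T^\sigma}^{-1}$. This gives
\begin{equation}\label{eq:lift}
g_\sigma:\Omega_\sigma\to W\setminus U,\qquad\Psi\circ g_\sigma=F,\qquad g_\sigma(z_\sigma)=z_\sigma .
\end{equation}
The map $g_\sigma$ has the same sign as $F$, it embeds each negative ball, and it is the identity on $\pa V$ near $z_\sigma$.

For a negative ball $B\subset\sigma$, let $W_B$ be the component of $W(T^\sigma)$ containing $z_\sigma$. Each block lies in boundedly many $W_B$. So, for some bounded $J$, we can assign to each $B$ two distinct indices in $\{1,\dots,J\}$, in such a way that balls whose sets $W_B$ meet get disjoint pairs.

\emph{Step 5. Extra sheets.}
Write $U=\Sigma\times[0,1]$, where $\Sigma$ is an $(n-1)$-manifold meeting each block in a ball. By the disc theorem we can use the same product structure on all copies of $S$. Choose $J$ parallel \emph{slits} $\Sigma_j=\Sigma'\times\{j/(J+1)\}$, where $\Sigma'$ is $\Sigma$ slightly shrunk away from the frontier of $U$. Open each slit into a \emph{lens} $\Lambda_j\subset U$, as $\pi_n^{-1}$ does in \ref{moves}.

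The lens $\Lambda_j$ meets each block in an $n$-ball and each copy of $S$ in an $(n-1)$-ball. So does $W$ cut along $\Sigma_j$, for the same reason as in Step 4. Identify the upper face of the lens with the lower bank of the cut, and the lower face with the upper bank. Extend this identification by coning, first over the $(n-1)$-balls and then over the $n$-balls. We obtain a positive, block-preserving map $w:W\to W$ such that
\begin{itemize}
\item $w$ is the identity outside $U$;
\item $w$ maps $W\setminus\bigcup\Lambda_j$ homeomorphically onto $W\setminus\bigcup\Sigma_j$;
\item $w$ maps the interior of $\Lambda_j$ homeomorphically onto $W\setminus\Sigma_j$;
\item $w$ restricts to the same map $w_S$ on all copies of $S$.
\end{itemize}
Along the edge of each slit, $w$ is a two-fold branched cover. Replace $F$ on $U$ by $\Psi\circ w$. This adds $J$ sheets and no negative simplices.

\emph{Step 6. Cancellation.}
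Fix a negative ball $B\subset\sigma$ with indices $j,j'$, and put $g=g_\sigma$ and $D=g(B)$. Let $B^+\subset\Lambda_j$ be the ball which $w$ maps onto $D$. The resulting homeomorphism $B\to B^+$ preserves $F$ and reverses orientation. We bring the two balls together by zipping twice.

A \emph{ribbon} along an arc is a thin flat $(n-1)$-ball, the product of the arc and a small $(n-2)$-ball. Our arcs are in general position. At the indicated points where they meet a branch locus, they do so at interior points of $(n-2)$-simplices. There the maps are products of a planar map and an identity, so the unions of ribbons below are flat.

Choose an arc $\gamma$ as follows. It starts on the edge of $\Lambda_{j'}$ and runs outside the lenses, close to the dividing disc through $z_\sigma$. It crosses $\pa V$ near $z_\sigma$, and it continues in $\Omega_\sigma$, outside the negative balls, to a point of $\pa B$. Extend $g$ by $w$ along the first part. Then $\Psi\circ g=F$ near $\gamma$, and $g$ is a local homeomorphism along the interior of $\gamma$. Since $n\ge3$, we may assume that $g$ embeds $\gamma$, and hence a ribbon $R_1$ along it. The ribbon ends in an $(n-2)$-ball $e\subset\pa B$.

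By \eqref{eq:lift}, $g(R_1)$ meets the slits only at its start. So it has a $w$-lift $R_1'$ in $\Lambda_{j'}$, with the same start as $R_1$ and with an end $e'$. The map $F$ is symmetric on $R_1\cup R_1'$, and we zip along this disc. This identifies $e$ with $e'$. Thus $B$ now touches the sheet $\Lambda_{j'}$.

Next choose a ribbon $\varrho$ in $W_B$ as follows. It starts on the edge of $\Sigma_j$, crosses $\Sigma_{j'}$ once, and otherwise misses the slits. It avoids $D$ and $g(R_1)$ until it arrives, from outside $D$, in the interior of $g(e)$. It then ends with a small $(n-1)$-ball lying in $\pa D$. Such a ribbon exists, because the slits, the ball $D$ and the arc $g(\gamma)$ do not separate $W_B$, and $R_1$ is thin.

The ribbon $\varrho$ has two lifts with a common start. The first, $R_2$, runs outside the lenses until the crossing, then in $\Lambda_{j'}$ to $e'=e$, and ends with a disc $\delta\subset\pa B$. The second, $R_2'$, runs in $\Lambda_j$ and ends with the corresponding disc $\delta'\subset\pa B^+$. The disc $\Delta=R_2\cup R_2'$ meets $B$ only in $\delta$ and $B^+$ only in $\delta'$, and $F$ is symmetric on it. The symmetry reverses the orientation of $\Delta$. On $\delta$ it agrees with the map $B\to B^+$, which also reverses orientation. Hence $B$ and $B^+$ lie on the same side of $\Delta$. Zipping along $\Delta$ therefore glues $B$ to $B^+$ along $\delta$, and we cancel them.

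For different negative balls, the parts of this construction inside the lenses are disjoint, by the choice of indices. The arcs outside the lenses are disjoint by general position. So all negative balls can be removed independently.

\emph{Step 7. Conclusion.}
The map $F:M_0\to N_m$ is now positive, and it equals $\xi\mapsto(L^mw_S(\xi),\nu^m)$ on each boundary sphere. It is piecewise of the form $P^k\circ a$ with $a$ affine. By \ref{conv}, only finitely many maps $a$ occur up to similarity. So the dilatation of $F$ is bounded.

The holes of $M_0$ lie within boundedly many tiles of generation one. Hence only finitely many manifolds $M_0$, with their boundary parametrizations, occur. These parametrizations are oriented like those of $X$, because $F$ and $L^mw_S$ are positive. By the disc theorem there is a positive homeomorphism $X\to M_0$ which respects them, and we may take it from a finite list. The proposition follows with $\varphi=L^m\circ w_S$. \qed
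\end{nonsec}

\section{Omitted values and the Kobayashi distance}

Proposition \ref{prop:cover} concerns one fixed configuration of holes. We now reach all configurations by composing boundedly many of these maps.

\begin{thm}\label{thm:ram}
For $n\ge3$ and $p\ge2$ there is $K=K(n,p)$ with the following property. Let $0<\rho\le1/100$, and let $a_1,\dots,a_p\in\Rn$ satisfy $\sqrt\rho\le|a_i-a_j|\le1$ for $i\ne j$. Then there is a $K$-quasimeromorphic map $R:\Sn\to\Sn$ with
\[
R^{-1}(\cB(a_i,\rho))=\cB(c_i,\ep_0),\qquad R^{-1}(a_i)=\{c_i\},\qquad i=1,\dots,p .
\]
\end{thm}

\begin{proof}
Say that one $p$-tuple of closed balls \emph{covers} another if a quasimeromorphic map of $\Sn$ of bounded dilatation pulls back the balls and centres of the second exactly to those of the first. This relation may be composed a bounded number of times.

\emph{Step 1. Self-similar maps.}
Let $F$ and $\mu$ be as in Proposition \ref{prop:cover}. We also allow $\mu=1$, with $F$ the identity. Put $\ep=\ep_0\mu^2$, $t_i(x)=c_i+\ep_0x$ and $t_i'(x)=c_i+\ep x$. The boundary conditions say that $F\circ t_i=t_i'\circ F$ on the unit sphere. Extend $F$ inwards by these equations, and outwards by the equation for $i=1$.

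The extension is a continuous self-map of $\Sn$ of finite multiplicity. It is $K$-quasiregular off a closed set which has dimension less than $1$, since $p\ep_0<1$. It is therefore absolutely continuous on almost all lines, with finite spherical energy, and so it is $K$-quasimeromorphic. For every word $\omega$ in $1,\dots,p$ we have
\begin{equation}\label{eq:words}
F^{-1}\big(t'_\omega\cB(0,1/\mu)\big)=t_\omega\cB(0,1),\qquad F^{-1}(t'_\omega(0))=\{t_\omega(0)\}.
\end{equation}
The second equation follows from the first by appending letters $1$. Every number $\ge1$ is comparable to one of the available values of $\log(1/\ep)$.

\emph{Step 2. Nests.}
Put $\delta=\min\{\ep_0\delta_0,17^{-p}/2\}$. A \emph{nest} of depth $\ell$ is a rooted tree of closed balls in levels $0,\dots,\ell$, with $p$ labelled leaves, all in level $\ell$. We require numbers $\delta_j\in[\delta,1/2]$ and \emph{ratios} $\ep_j\le\delta_j/4$, $1\le j\le\ell$, such that the children of a ball $\cB(b,r)$ of level $j-1$ have radius $\ep_jr$, and have centres in $\cB(b,r/2)$ at mutual distances at least $\delta_jr$. The numbers $L_j=\log(1/\ep_j)$ are the \emph{lengths} of the nest.

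If two nests have the same labelled tree and comparable lengths, then their leaves cover each other. Indeed, in each ball there is a uniformly bi-Lipschitz map, after scaling, which is the identity on the boundary and takes the balls of relative radius $\delta_j/3$ about the centres of the children to the corresponding balls by homotheties. This follows from the connectedness of the space of configurations and compactness. Radial stretchings of the remaining rings complete a quasiconformal homeomorphism.

For a given tree and ratios $\ep_j\le\ep_0$, let $\cN(\ep_1,\dots,\ep_\ell)$ be the following nest. Its root is $\cB(0,1)$, and a child of $\cB(b,r)$ has centre $b+rc_i$, where $i$ is the least label of a leaf in that child.

\emph{Step 3. Induction on the depth.}
We claim that the balls $\cB(c_i,\ep_0)$ cover the leaves of any nest with $L_j\le\Lambda L_\ell$ for all $j$, with a dilatation depending only on $n,p,\ell,\Lambda$.

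Let $L=L_1$ if $\ell=1$, and $L=\min_{j<\ell}L_j$ otherwise. Put $k_j=\lceil L_j/L\rceil$. Then $k_jL$ is comparable to $L_j$ for every $j$, including $j=\ell$. Choose $F$ with $\log(1/\ep)$ comparable to $L$. Since $t_it_1^{k-1}(x)=c_i+\ep_0^kx$, \eqref{eq:words} shows that the leaves of
\[
\cN(\ep_0^{k_1},\dots,\ep_0^{k_\ell})\quad\text{cover those of}\quad\cN(\ep^{k_1},\dots,\ep^{k_{\ell-1}},\ep^{k_\ell}/\mu).
\]
By Step 2, the latter cover the given leaves. If $\ell=1$, then $k_1=1$ and we are done. Otherwise $k_j=1$ for some $j<\ell$. Deleting level $j$ from the first nest leaves a nest of depth $\ell-1$, with separation $\ep_0\delta_0$ in the merged level. It satisfies the hypothesis with a larger $\Lambda$, and the claim follows by induction.

\emph{Step 4. The given balls are the leaves of such a nest.}
Suppose that a level consists of at least two balls of radius $r$ whose centres have least distance $\Delta>8r$. This holds for the balls $\cB(a_i,\rho)$. Start with $r'=\Delta$. As long as two centres are within $16r'$, discard one and replace $r'$ by $17r'$. The balls of radius $2r'$ about the remaining centres form the level above, and there are fewer of them. We thus obtain a nest of depth $\ell<p$. In it, $L_\ell\ge\log(1/\sqrt\rho)$ and $L_1+\dots+L_{\ell-1}\le\log(2\cdot17^p/\sqrt\rho)$. So Step 3 applies with $\Lambda=\Lambda(p)$.
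\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thm:picard}.}
We may assume that the points $a_1,\dots,a_q$ lie in $\Rn$ and form a set of diameter $1$. Apply Theorem \ref{thm:ram} with $p=q$ and $\rho\to0$. The maps $R$ omit the $a_i$ in $\Sn\setminus\{c_1,\dots,c_q\}$. They do not form a normal family there, since a limit would be quasimeromorphic and equal to $a_i$ in a punctured ball about $c_i$, for each $i$. By R.~Miniowitz's rescaling lemma \cite{Mi}, suitable rescalings in the source converge locally uniformly to a nonconstant $K$-quasimeromorphic map of $\Rn$. By Hurwitz's theorem, this map omits the $a_i$. \qed
\end{nonsec}

\begin{nonsec}{\bf Proof of Theorem \ref{thm:kob}.}
Normalize $G$ at $x$ and put $\beta=\beta_{G,q}(x)$. If $\card E\le q$, let $\beta$ be an arbitrarily large finite number. By Lemma \ref{lem:beta} and subdivision of a curve, it suffices to bound $\kappa_{G,K}(x,y)$ when $\sigma_G(x,y)\le2^{-q-2}\beta$. M\"obius maps give $\kappa_{G,1}\le C(1+\sigma_G)$, so we may assume that $\beta$ is large.

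Cover $E$ by $q$ balls $\cB(a_i,\rho)$ with $a_i\in E$ and $\rho=e^{1-\beta}$. As long as two centres are closer than $\sqrt\rho$, discard one and replace $\rho$ by $2\sqrt\rho$. We end with $p\le q$ balls covering $E$, and with $t=\log(1/\rho)\ge2^{-q-1}\beta$. Since $\diam E=1$, we have $p\ge2$. The map $R$ of Theorem \ref{thm:ram} sends the fixed domain $X_0=\Sn\setminus\bigcup\cB(c_i,\ep_0)$ onto $\Sn\setminus\bigcup\cB(a_i,\rho)\subset G$.

For each $i$ choose $j$ with $|a_i-a_j|\ge1/4$, and put $u_i(z)=\log(|z-a_j|/|z-a_i|)$. Then $u_i\ge t-2$ in $\cB(a_i,\rho)$, and the extremal $u_i\circ R$ satisfies $|u_i\circ R|\le t+1$ in $X_0$. By the boundary H\"older estimate, $u_i\circ R>t/2$ within a distance $c(n,q)>0$ of $S(c_i,\ep_0)$. On the other hand, $u_i(x)=0$, and $u_i(y)\le\sigma_G(x,y)\le t/2$ by \eqref{eq:grad}. Hence $x$ and $y$ have preimages in a compact subset of $X_0$ which depends only on $n$, $p$ and $q$. These preimages are joined by a bounded chain of $1$-discs in $X_0$. Its image under $R$ is a chain of $K$-discs in $G$. \qed
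\end{nonsec}

\begin{nonsec}{\bf Proof of Corollary \ref{cor:all}.}
The Schwarz property says that $d\le C_K\kappa_{G,K}$ for every $K$. So the first assertion follows from Theorems \ref{thm:SP} and \ref{thm:kob}.

If $\beta_{G,r}\le C\beta_{G,q}$, then $h_{G,q}\le Ch_{G,r}$. Conversely, suppose that $h_{G,q}\le C(1+h_{G,r})$. Given $x$ and a finite $t\le\beta_{G,r}(x)/4$, choose $y$ with $\sigma_G(x,y)=t$. Then $h_{G,r}(x,y)\le1/2$, and Lemma \ref{lem:beta} gives $\log(1+2t/\beta_{G,q}(x))\le3C$. Thus $\beta_{G,r}/\beta_{G,q}$ is bounded. \qed
\end{nonsec}

\begin{nonsec}{\bf Example.}
Let $n\ge3$ and $E=\{0,\infty\}\cup\{t_je_1:j\ge1\}$, where $t_j>0$ and $t_{j+1}/t_j\to0$. When $G$ is normalized at $-t_je_1$, the set $E$ tends to a set of three points. So $\beta_{G,2}$ stays bounded along this sequence, while $\beta_{G,3}\to\infty$. By Corollary \ref{cor:all}, the Beardon--Pommerenke metric $h_{G,2}$ does not have the Schwarz property, although $G$ omits infinitely many points.

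Now replace the points $t_je_1$ by sets $t_jA_j$, where $A_j\subset S^{n-1}$ and, for each $k\ge1$, one fixed set of $k$ points occurs infinitely often. Then no $h_{G,q}$ has the Schwarz property. So $q$ must depend on $K$ in Theorem \ref{thm:SP}, even for this single target domain.
\end{nonsec}

\begin{nonsec}{\bf Open problem.}
In the plane, one map, the universal covering, realizes the hyperbolic metric everywhere. Let $n\ge3$ and $\card E>q$. Is there a single $K(n,q)$-quasimeromorphic map $f:\Bn\to G$ such that, for every $z$, the image of the hyperbolic ball of radius $1$ about $z$ contains the $h_{G,q}$-ball of radius $c(n,q)>0$ about $f(z)$?
\end{nonsec}

\end{document}
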